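\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\gA}{\mathfrak A}
\newcommand{\gB}{\mathfrak B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vep}{\varepsilon}
\newcommand{\cl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\begin{center}
{\bf\Large Vertex Operators and the $E_8$ Spectrum\\[2mm] of the Dilute $A_3$ Model}
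\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
The dilute $A_3$ face model in regime 2 is the solvable lattice counterpart of the critical Ising model in a magnetic field. By composing vertex operators, we prove that the joint spectrum of its transfer matrices on the infinite chain contains eight indecomposable families of excitations. Near criticality their masses are asymptotic to $p^{8/15}$ times the entries of a Perron--Frobenius vector of $E_8$. We also prove that there are no other excitations below twice the lowest mass. The Bethe ansatz and the string hypothesis are not used.
\end{abstract}

\section{Introduction}

Zamolodchikov \cite{Za} predicted that the critical planar Ising model perturbed by a magnetic field has eight particles, whose masses form a Perron--Frobenius vector of the $E_8$ diagram. Three of them lie below the two-particle threshold, with ratios $1:2\cos\frac\pi5:2\cos\frac\pi{30}$. For the nearest-neighbour Ising model a mass gap is known \cite{CJN}, but these ratios are not.

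The dilute $A_3$ model \cite{WNS,Ro,WPSN} is a solution of the Yang--Baxter equation whose elliptic nome $p$ plays the part of the magnetic field. Bazhanov, Nienhuis and Warnaar \cite{BNW} obtained the $E_8$ spectrum for it from a conjectured list of string solutions of the Bethe equations. The list was tested numerically in \cite{GN} and used to compute dispersion relations in \cite{MO,BS}. Suzuki \cite{Su} replaced it by analyticity properties observed numerically. Hara, Jimbo, Konno, Odake and Shiraishi \cite{HJKOS} found the eight particles in a free field realization, whose identification with the lattice model is an assumption. To our knowledge there has been no proof that this model has the predicted masses, even for the first ratio. See \cite{FK} for a recent discussion of rigour in the simpler six-vertex case.

In this paper we give such a proof, valid for every $0<p<1$ (Theorem \ref{main}). We show that all eight excitations and all their products belong to the spectrum. We determine the spectrum completely below twice the lowest mass. We do not prove that the products exhaust the spectrum above that threshold, and we make no claim about the nearest-neighbour Ising model.

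The method comes from Konno's treatment of elliptic weight functions \cite{Ko}. There a function of many variables is obtained from a composition of type I vertex operators, and its properties are read off from the two-body exchange relation. We apply this to compositions whose arguments lie on the wheel loci. It is used in three ways.
\begin{itemize}
\item[1)] The wheel conditions remove poles of the exchange matrices, so that a composition continues beyond the physical strip. This restricts the spectrum (Sec.\ref{cont}).
\item[2)] For eight compositions the continuation ends at a true singularity, where a particle is emitted (Sec.\ref{edge} and Sec.\ref{emit}).
\item[3)] The poles met in moving one more vertex operator through the composition identify this particle (Sec.\ref{ident}).
\end{itemize}

For this the vertex operators have to act on the physical space of states. Their expected properties were formulated in \cite{JMN,FJMMN}. We derive them with the help of the spectral flow \cite{BMNS}, the Cuntz operators of a split state \cite{Ma}, and the argument of Borchers \cite{Bo} in the form given by Florig \cite{Fl}. We also use the lattice boost of Tetel'man \cite{Te} and the link between inversion identities and quasi-local charges found in \cite{IMP}.

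Section 2 defines the model. Section 3 constructs the transfer matrix of the infinite chain and states the result. Section 4 constructs the vertex operators, Section 5 studies their compositions, and Section 6 proves the theorem. Appendix A contains the low temperature limit of the weights, and Appendix B the locality estimates.

\section{Preliminaries}

\subsection{Theta functions}
Let $0<p<1$, $x=\exp(\pi^2/(16\log p))$ and $\omega=2\pi/|\log x|$. Then $e^{-\pi\omega/60}=p^{8/15}$. We set
\[
[u]=\sum_{n\in\Z}(-1)^nx^{(u-16+32n)^2/64},\qquad \{u\}=\sum_{n\in\Z}x^{(u-16+32n)^2/64}.
\]
Up to a common constant these are $\vartheta_1(\pi u/32,p)$ and $\vartheta_4(\pi u/32,p)$. In these units the parameter $\lambda=5\pi/16$ of regime 2 equals $10$. \emph{The strip} means $0\le\re u\le30$.

\subsection{Paths and local operators}
A \emph{path} is a sequence of heights $a_j\in\{1,2,3\}$ with $|a_j-a_{j+1}|\le1$. An \emph{edge} is a path $e=(c,a)$ of one step, and $\bar e=(a,c)$.

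Let $\gA_{[i,j]}$ be the algebra of operators on the span of the paths $(a_i,\dots,a_j)$ which preserve $a_i$ and $a_j$. Let $\gA,\gA_+,\gA_-$ be the $C^*$-algebras generated by the intervals in $\Z$, $[0,\infty)$, $(-\infty,0]$. Let $\gB_n$ be the algebra of operators on the paths $(a_0,\dots,a_n)$ which preserve $a_n$, and let $\gB\supset\gA_+$ be the closure of $\bigcup_n\gB_n$. We write $\tau$ for the shift to the right, $P_a$ for the projection onto $a_0=a$, and $s_{(c,a)}$ for the partial isometry $(a,\dots)\mapsto(c,a,\dots)$.

\subsection{The face weights}
The operator $W_j(u)$ changes $a_j$ from $a$ to $b$ with amplitude $W^{lr}_{ab}(u)$, where $l=a_{j-1}$ and $r=a_{j+1}$. The amplitude is symmetric in $a,b$ and in $l,r$. With $a'=a\pm1$ and $S_a=(-1)^a[40a]/\{20a\}$, it is given by \cite{WNS,WPSN}
\begin{align*}
W^{aa}_{aa}&=\frac{[60-u][30+u]}{[60][30]}-\sum_\pm\frac{S_{a\pm1}\{20a\mp50\}}{S_a\{20a\pm10\}}\frac{[u][30-u]}{[60][30]},\\
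W^{a'a}_{aa}&=\frac{[30-u]\{\pm20a+10-u\}}{[30]\{\pm20a+10\}},\qquad
W^{aa}_{aa'}=\sqrt{\frac{S_{a'}}{S_a}}\,\frac{[u]\{\pm20a-20+u\}}{[30]\{\pm20a+10\}},\\
W^{aa'}_{aa'}&=\frac{\sqrt{\{\pm20a+30\}\{\pm20a-10\}}}{\{\pm20a+10\}}\frac{[u][30-u]}{[20][30]},\\
W^{13}_{22}&=\frac{[20-u][30-u]}{[20][30]},\qquad
W^{22}_{13}=-\frac{\sqrt{S_1S_3}}{S_2}\frac{[u][10-u]}{[20][30]},\\
W^{aa}_{a'a'}&=\frac{[30-u][\pm40a+20+u]+(S_{a'}/S_a)[u][\pm40a-10+u]}{[30][\pm40a+20]}.
\end{align*}
Here $S_1,S_2,S_3>0$ and $S_0=S_4=0$. We have $W_j(0)=1$, and the following relations hold \cite{WNS,WPSN}:
\begin{gather}
W_j(u)W_{j+1}(u+v)W_j(v)=W_{j+1}(v)W_j(u+v)W_{j+1}(u),\label{YB}\\
W_j(u)W_j(-u)=\varrho(u):=\frac{[20-u][20+u][30-u][30+u]}{[20]^2[30]^2},\label{inv}\\
W^{lr}_{ab}(u)=\sqrt{S_aS_b/(S_lS_r)}\;W^{ab}_{lr}(30-u).\label{cross}
\end{gather}
By inspection $W^{lr}_{ab}(u+32)=(-1)^{l+r+a+b}W^{lr}_{ab}(u)$.

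Define $H(l,a,r)=H(r,a,l)$ by
\[
H(1,2,1)=H(2,3,2)=2,\qquad H(1,2,2)=H(2,2,2)=H(2,3,3)=H(3,3,3)=1,
\]
and $H=0$ otherwise. Let $(g_1,g_2,g_3)=(0,2,16)$. The next lemma is proved in Appendix A.

\begin{lem}\label{low}
With $\zeta=x^u$ we have
$W^{lr}_{ab}(u)=x^{u(u-30)/32}\zeta^{(g_l+g_r-g_a-g_b)/32}\,\widehat W^{lr}_{ab}(x,\zeta)$.
The function $\widehat W$ is holomorphic near $\{0\le x<1,\ |\zeta|=1\}$, and $\widehat W^{lr}_{ab}(0,\zeta)=\delta_{ab}\zeta^{H(l,a,r)}$.
\end{lem}

\begin{lem}\label{wheel}
Let $s\in\{2,12\}$ and let $v\equiv-s$ or $v\equiv30$ modulo $32\Z+i\omega\Z$. Then
$W_j(s)W_{j\pm1}(v+s)W_j(v)=0$.
\end{lem}
\begin{proof}
A shift of $u$ by $32$ or $i\omega$ multiplies $W^{lr}_{ab}(u)$ by a scalar and by a factor of the form $\chi_a\chi_b/(\chi_l\chi_r)$. In the product these factors cancel at the summed height. So we may take $v=-s$ or $v=30$. For $v=-s$ the product is $\varrho(s)=0$. For $v=30$ we have $W^{lr}_{ab}(30)=\delta_{lr}\sqrt{S_aS_b}/S_l$. Applying \eqref{cross} to the middle factor, we find that each matrix element is a multiple of an element of $W(s)W(-s)=0$.
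\end{proof}

\subsection{Normalization}
For $|\re u|<2$ write $\log(x^{-u^2/16}\varrho(u))=k_0+\sum_{n\ge1}k_n(x^{nu}+x^{-nu})$. For $-2<\re u<32$ set
\[
\kappa(u)=x^{u(u-30)/32}\exp\Big(\frac{k_0}2+\sum_{n\ge1}k_n\frac{x^{nu}+x^{n(30-u)}}{1+x^{30n}}\Big).
\]
Then $\kappa(u)\kappa(-u)=\varrho(u)$ and $\kappa(30-u)=\kappa(u)$. These relations continue $\kappa$ holomorphically to $-30\le\re u\le60$. Its zeros there are simple, and modulo $i\omega$ they are
\begin{equation}\label{zeros}
-30,\ -20,\ -12,\ -2,\quad 32,\ 42,\ 50,\ 60.
\end{equation}
We put $U_j(u)=W_j(u)/\kappa(u)$. It is unitary for $\re u=0$. By Lemma \ref{low} it is analytic in $(x,\theta)$ down to $x=0$, where $x^u=e^{i\theta}$.

\section{The Transfer Matrix}

\subsection{The finite chain}
On cyclic paths of length $L$ define
\[
\langle b|T_L(u)|a\rangle=\prod_{j\in\Z/L}U^{b_j\,a_{j+1}}_{a_j\,b_{j+1}}(u).
\]
These matrices commute and have period $i\omega$, and $T_L(0)$ is the shift. By \eqref{cross}, $T_L(30-u)$ is both the transpose and the mirror image of $T_L(u)$. In particular $T_L(u)^*=T_L(30-\bar u)$.

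Let $M_n(u)=U_n(u)\cdots U_1(u)$. For $A\in\gA_{[0,L+1]}$ put
\[
\langle b|\cl A|a\rangle=\langle b_0,\dots,b_{L-1},b_0,a_0|A|b_0,a_0,\dots,a_{L-1},a_0\rangle .
\]
Then $T_L=\cl{M_L}$ and $\|\cl A\|\le7\|A\|$. Moreover $\cl{A'A}=A'\cl A$ for $A'\in\gA_{[0,L]}$. The maximum principle gives $\|T_L(u)\|\le7$ on the strip. The following is proved in Appendix B.

\begin{lem}\label{decay}
Fix a compact set of $(x,\theta)\in[0,1)\times\mathbb R$. There is $\gamma<1$ such that the following hold uniformly on a complex neighbourhood of it.
\begin{itemize}
\item[(1)] For $B\in\gB_k$, $\Ad M_n(u)(B)$ converges to a limit $\beta_u(B)$ with increments $O(\gamma^n)\|B\|$.
\item[(2)] $T_L(u)T_L(-u)^t=1+O(\gamma^L)$.
\end{itemize}
\end{lem}

For $\re u=0$, $\beta_u$ is an automorphism of $\gB$ preserving $\gA_+$. Its inverse on $\gB_k$ is $\Ad M_k(u)^{-1}$. For local $A,B\in\gA_+$ we obtain
\begin{equation}\label{inter}
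\cl{M_LA}=\beta_u(A)T_L+o(1),\qquad T_LB=\cl{M_L\tau(B)}=\beta_u(\tau B)T_L+o(1).
\end{equation}
Here $\beta_u$ is truncated at $n=\lfloor L/2\rfloor$, and the errors are exponentially small.

For large $L$ define the winding number operator
\[
\cN_L=\frac1{2\pi i}\oint_{|\zeta|=1}T_L^{-1}\,dT_L .
\]
It is self-adjoint with integer eigenvalues. At $x=0$ it equals $\cN^0=\sum_jH(a_{j-1},a_j,a_{j+1})$.

Now fix $x>0$. Let $\cR_N$ be the set of functions $r$ holomorphic near the strip which have period $i\omega$, have $2N$ zeros in the strip modulo $i\omega$, and satisfy
\[
r(30-\bar u)=\overline{r(u)},\qquad |r(u)|=1\quad(\re u=0).
\]
Such a function is determined up to sign by its zeros. It extends meromorphically by $r(-\bar u)=1/\overline{r(u)}$.

Let $t(u)$ be an eigenvalue of $T_L(u)$ with $\cN_L=N$. By the argument principle it has $2N$ zeros $z$. By Lemma \ref{decay}(2), $t(u)\overline{t(-\bar u)}=1+O(\gamma^L)$ in a fixed neighbourhood of $\re u=0$. Hence the zeros keep a distance from the boundary which is independent of $L$ and $N$, and
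\begin{equation}\label{green}
-\log|t(u)|=\sum_zG(u,z)+O(\gamma^L),
\end{equation}
where $G$ is the Green function of the strip modulo $i\omega$. For fixed $N$ these eigenvalues therefore approach a compact subset of $\cR_N$, uniformly near the strip.

\subsection{The infinite chain}
Let $\cF$ (resp. $\cH$) be the $\ell^2$ space on the paths indexed by $\Z$ (resp. $\Z_{\ge0}$) with $a_j=1$ for almost all $j$. The algebra $\gA$ (resp. $\gB$) acts irreducibly on it. Let $\Omega\in\cF$ be the constant path, and let $\cF_N$ be the eigenspace $\cN^0=N$.

The function $\cN^0$ is additive over excursions from height $1$. The excursions of weight at most $3$ are
\begin{equation}\label{count}
\begin{split}
\cN^0=2:&\quad 2,\ 22,\ 232,\ 2332;\\
\cN^0=3:&\quad 222,\ 2232,\ 2322,\ 22332,\ 23322,\ 23332.
\end{split}
\end{equation}
If $\mathsf n$ is the number of heights different from $1$, then $\mathsf n/3\le\cN^0\le2\mathsf n$. The next proposition is proved in Appendix B.

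\begin{prop}\label{flow}
There are unitaries $V_L$, commuting with the shift, with the following properties.
\begin{itemize}
\item[(1)] $\|V_L1_{\cN^0=N}V_L^*-1_{\cN_L=N}\|\to0$ for each $N$.
\item[(2)] For local $A$, $V_L^*AV_L$ converges to $\alpha(A)$, where $\alpha$ is an automorphism of $\gA$.
\item[(3)] There are a unitary $V\in\gA$ and automorphisms $\alpha^\pm$ of $\gA_\pm$ fixing the $P_a$, such that $\alpha=\Ad V\circ\alpha^\pm$ on $\gA_\pm$.
\item[(4)] $\alpha^+$ extends to an automorphism of $\gB$, and there is a unitary $V'\in\gA_+$ with $\alpha^+(s_eBs_f^*)=V's_e\alpha^+(B)s_f^*V'^*$.
\end{itemize}
\end{prop}

From now on $\gA$ acts on $\cF$ through $\alpha$, and $\gB$ acts on $\cH$ through $\alpha^+$. The vector $V_L|1\cdots1\rangle$ is shift invariant and approximates the unique eigenvector with $\cN_L=0$. Its eigenvalue tends to $1$, and by \eqref{green} it is the dominant one inside the strip. Thus $\cF$ is the vacuum sector of the infinite chain.

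By \eqref{inter} and translation invariance, $V_L^*T_L(u)V_L$ converges on each fixed path of $\cF$, uniformly for $\re u=0$. By reflection it converges for $\re u=30$, and hence on the whole strip. The limits $T(u)$ commute and preserve each $\cF_N$. They satisfy $T(u)^*=T(30-\bar u)$ and $T(u)\Omega=\Omega$, and $T(0)$ is the shift of paths. Also
\begin{equation}\label{TB}
T(u)B\Omega=\beta_u(\tau B)\Omega\qquad(B\in\gA_+,\ \re u=0).
\end{equation}
Norms of polynomials in the $T_L(u)$ cannot increase in a strong limit. So the $T(u)|_{\cF_N}$ have a joint spectral measure with compact support $\Sigma_N\subset\cR_N$. We call $\Sigma=\bigcup_N\Sigma_N$ \emph{the spectrum}. By compactness and \eqref{green},
\begin{equation}\label{sector}
\begin{gathered}
T(u)|_{\cF_N}\text{ is norm continuous on the strip},\\
\|T(u)|_{\cF_N}\|\le\delta(u)^N\text{ with }\delta(u)<1\text{ for }0<\re u<30 .
\end{gathered}
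\end{equation}
The Hamiltonian $-T_L(0)^{-1}T_L'(0)=-\sum_jU_j'(0)$ becomes the function $\cE(r)=-r'(0)/r(0)$ on $\Sigma$.

\subsection{Statement of the result}
The following sets are those found by the Bethe ansatz in \cite{MO,BS}:
\begin{equation}\label{I}
\begin{array}{lll}
I_1=\{1,11\},&I_2=\{7,13\},&I_3=\{2,10,12\},\\
I_4=\{6,10,14\},&I_5=\{3,9,11,13\},&I_6=\{6,8,12,14\},\\
I_7=\{4,8,10,12,14\},&I_8=\{5,7,9,11,13,15\}.&
\end{array}
\end{equation}
Define
\[
r_j(u)=\pm\prod_{a\in I_j}\prod_{n\in\Z}\frac{\sin\frac{\pi(u+in\omega)}{30}-\sin\frac{\pi a}{30}}{\sin\frac{\pi(u+in\omega)}{30}+\sin\frac{\pi a}{30}},\qquad
C_j=\{r_j(\cdot-i\theta):\theta\in\mathbb R/\omega\Z\},
\]
and let $m_j=\min_{C_j}\cE$.

\begin{thm}\label{main}
For each $0<p<1$ and a suitable choice of the signs of the $r_j$, the following hold.
\begin{itemize}
\item[(1)] For $1\le j\le8$ we have $C_j\subset\Sigma$ and $C_j\Sigma\subset\Sigma$. No element of $C_j$ is a product of two non-constant elements of $\Sigma$.
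\item[(2)] $\Sigma_0=\{1\}$, $\Sigma_1=\emptyset$, $\Sigma_2=C_1\cup C_2$ and $\Sigma_3=C_3\cup C_4$. Each of these four circles carries Lebesgue spectrum of multiplicity one.
\item[(3)] $\cE\ge Nm_1/2$ on $\Sigma_N$. Hence the spectral gap is $m_1$, and every $r\in\Sigma$ with $0<\cE(r)<2m_1$ lies on $C_1\cup\dots\cup C_4$.
\item[(4)] $m_j=\sum_{a\in I_j}\mu(a)$, where
\[
\mu(a)=\frac\pi{15}\sum_{n\in\Z+\frac12}\frac{\sin\frac{\pi a}{30}\cosh\frac{\pi n\omega}{30}}{\sin^2\frac{\pi a}{30}+\sinh^2\frac{\pi n\omega}{30}}.
\]
In particular $m_j\sim\frac{4\pi}{15}\,p^{8/15}\sum_{a\in I_j}\sin\frac{\pi a}{30}$ as $p\to0$.
\end{itemize}
\end{thm}

\noindent{\it Remark.} The signs affect neither $\cE$ nor $|r_j|$. With $\phi=2\cos\frac\pi5$, the limits of $m_j/m_1$ are
\[
1,\ \ \phi,\ \ 2\cos\tfrac\pi{30},\ \ 2\phi\cos\tfrac{7\pi}{30},\ \ 2\phi\cos\tfrac{2\pi}{15},\ \ 2\phi\cos\tfrac\pi{30},\ \ 2\phi^2\cos\tfrac{7\pi}{30},\ \ 2\phi^2\cos\tfrac{2\pi}{15}.
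\]
These are the ratios of \cite{Za}. For small $p$ exactly three circles reach below $2m_1$.

\section{Vertex Operators}

\subsection{The half chain}
Put $\cH_a=P_a\cH$ and $\Phi_e=V's_e$. Then $s_eBs_f^*$ acts on $\cH$ as $\Phi_eB\Phi_f^*$. By Proposition \ref{flow}(3), $V$ identifies $\cF$ with $\bigoplus_a\cH_a^-\otimes\cH_a$, where $\gA_-$ and $\gA_+$ act irreducibly on the two factors of each summand.

The closure of $\gA_+\Omega$ is invariant under $T(u)$ for $\re u=0$, by \eqref{TB}. By analyticity it is invariant under $T(30)=T(0)^{-1}$. Hence it contains $\tau^{-n}(\gA_+)\Omega$ for all $n$, and it equals $\cF$. The same holds for $\gA_-$. So the Schmidt decomposition of $\Omega$ has full rank on both sides, and we may identify
\[
\cF=\bigoplus_a\{\text{Hilbert--Schmidt operators on }\cH_a\},\qquad\Omega=\rho^{1/2}.
\]
Here $\rho$ is an injective density matrix, and $\gA_+$, $\gA_-$ act by left and right multiplications. Formulas with unbounded powers of $\rho$ are understood on matrix elements between its eigenvectors.

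For $e=(c,a)$ let $T_e(u)=P_cT(u)P_a$. By \eqref{TB},
\begin{equation}\label{Te}
T_e(u)B\rho^{1/2}=\beta_u(s_eBs_e^*)\rho^{1/2}\qquad(B\in\gA_+,\ \re u=0).
\end{equation}
Translation invariance gives $\sum_e\Phi_e^*\rho\Phi_e=\rho$. So $\widetilde\Phi_e=\rho^{-1/2}\Phi_e^*\rho^{1/2}$ is bounded, and $T_e(0)X=\Phi_eX\widetilde\Phi_e$.

\begin{prop}\label{boost}
Let $\Delta^zX=\rho^zX\rho^{-z}$. Then $T_e(u)=\Delta^{u/60}T_e(0)\Delta^{-u/60}$ on the strip.
\end{prop}
\begin{proof}
Let $\cF^+$ and $\cF^-$ be the closures of $\{A\rho^{1/2}\}$ and $\{\rho^{1/2}A\}$, with $A$ self-adjoint and block diagonal. The trace $\tr(XY)$ is real if $X,Y$ both lie in $\cF^+$, or both in $\cF^-$. By \eqref{Te} and Kaplansky's density theorem, $T_e(u)$ preserves $\cF^+$ for $\re u=0$. By reflection it preserves $\cF^-$ for $\re u=30$.

Take self-adjoint block diagonal $A,B$ which are finite matrices in an eigenbasis of $\rho$, and put
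\[
f(z)=\tr\Big(\rho^zB\rho^{1/2-z}\cdot T_e(60z)\big[\rho^zA\rho^{1/2-z}\big]\Big),\qquad0\le\re z\le\tfrac12 .
\]
This function is bounded, continuous, holomorphic inside, and real on both boundary lines. Hence it is constant, and the claim follows by linearity in $A$ and $B$.
\end{proof}

In particular, the unitaries $\Delta^{it}$ act on the spectral measure by imaginary translations of $u$.

\subsection{The commutation relations}

\begin{thm}\label{VO}
There is a self-adjoint operator $K$ on $\cH$ which is bounded below, has pure point spectrum and commutes with the $P_a$. There are contractions $\Phi_e(u):\cH_a\to\cH_c$ for $e=(c,a)$, strongly continuous on the strip and holomorphic inside. For some non-zero constants $c_e,c_e'$ they satisfy
\begin{align}
e^{-tK}\Phi_e(u)&=\Phi_e(u+t)e^{-tK}\qquad(\re t\ge0),\label{hom}\\
\Phi_e(u)^*&=c_e\Phi_{\bar e}(30-\bar u),\label{adj}\\
\Phi_{la}(u)\Phi_{ar}(v)&=\sum_b\Phi_{lb}(v)\Phi_{br}(u)\,U^{lr}_{ba}(u-v),\label{exch}\\
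T(u)X&=\sum_ec_e'\,\Phi_e(u)X\Phi_{\bar e}(u).\label{TPhi}
\end{align}
For $\re u=0$ they also satisfy
\begin{equation}\label{cuntz}
\Phi_e(u)^*\Phi_f(u)=\delta_{ef}P_a,\qquad\sum_e\Phi_e(u)\Phi_e(u)^*=1,\qquad\Phi_e(u)^*\gB\,\Phi_f(u)\subset\gB .
\end{equation}
\end{thm}

\begin{proof}
Let $u,v$ be imaginary in Steps 1--3.

\emph{Step 1.} Put $\Phi_e^0(u)=\rho^{u/60}\Phi_e\rho^{-u/60}$. By Proposition \ref{boost} and \eqref{Te}, $\beta_u(s_eBs_e^*)$ acts as $\Phi^0_e(u)B\Phi^0_e(u)^*$ for $B\in\gA_+$. Thus the irreducible representation of $\gB$ and its composition with $\beta_u$ have a common vector state. Hence $\beta_u=\Ad\Gamma(u)$ for a unitary $\Gamma(u)$. Define $\Phi_e(u)=\Gamma(u)\Phi_e$. Then \eqref{cuntz} holds.

By Schur's lemma, $\Phi_e(u)=\lambda_e(u)\Phi_e^0(u)$ with $|\lambda_e|=1$. Fix the phase of $\Gamma(u)$ by $\lambda_{22}=1$. Then $\lambda_e(0)=1$, and $\lambda_e$ is continuous because $\beta_u(s_eBs_{22}^*)$ is.

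\emph{Step 2.} Repeated use of \eqref{YB} gives
\[
M_n(v)\,\tau M_n(u)\,U_1(u-v)=U_{n+1}(u-v)\,M_n(u)\,\tau M_n(v).
\]
Conjugate a local operator by both sides and let $n\to\infty$. The factor $U_{n+1}$ has no effect in the limit. The unitaries implementing the two resulting automorphisms therefore agree up to a phase. This gives \eqref{exch} with an extra phase $\varphi(u,v)$ on the right.

\emph{Step 3.} By Step 2, $(\Phi^0_{lb}(v)\Phi^0_{br}(u))^*\Phi^0_{la}(u)\Phi^0_{ar}(v)$ is a scalar on $\cH_r$. So it is unchanged by conjugation with $\rho^{it}$. No weight vanishes identically, and hence
\[
\varphi(u,v)\,\frac{\lambda_{lb}(v)\lambda_{br}(u)}{\lambda_{la}(u)\lambda_{ar}(v)}
\]
depends only on $u-v$. Taking all heights equal to $2$, we get $\varphi=\varphi(u-v)$. Taking $a=b$, we see that $\lambda_{la}/\lambda_{ar}$ is a character. So $\lambda_e(u)=e^{d_eu}$ with $d_e$ real. Taking $b=r=2$, we get $d_{la}=d_{l2}-d_{a2}$. Thus $\Phi_e(u)=e^{-uK}\Phi_ee^{uK}$ with $K=-\frac1{60}\log\rho-\sum_ad_{a2}P_a$.

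\emph{Step 4.} Compare Proposition \ref{boost} at $u=30$ with $T_e(30)=T_{\bar e}(0)^*$. Both sides are products of a left and a right multiplication. So $\rho^{1/2}\Phi_e\rho^{-1/2}$ is a non-zero multiple of $\Phi_{\bar e}^*$. The three lines theorem now extends $\Phi_e(u)$ boundedly to the strip, and \eqref{hom}, \eqref{adj} and \eqref{TPhi} follow. Strong continuity is clear on eigenvectors of $K$.

\emph{Step 5.} For imaginary $u$ we have
\begin{equation}\label{phase}
\Phi_{lb}^*\Phi_{la}(u)\Phi_{ar}=\varphi(u)U^{lr}_{ba}(u)\Phi_{br}(u).
\end{equation}
Non-zero matrix elements of $\Phi_e(u)$ between eigenvectors of $K$ are bounded above and below on the strip. So is the largest entry of $U(u)$, since $W^{13}_{22}$ and $W^{22}_{13}$ have no common zero. Hence $\varphi$ extends to a bounded holomorphic function. By \eqref{cuntz} and \eqref{phase}, $\|\Phi_{la}(u)\|\le C|\varphi(u)|$, so $1/\varphi$ is bounded too.

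Set all heights equal to $2$ in \eqref{phase}, take adjoints, and use \eqref{adj} and \eqref{cross}. This gives $|\varphi|=1$ on $\re u=30$. Thus $\varphi$ is constant, and $\varphi(0)=1$. Now \eqref{exch} extends to the strip by analyticity.

Finally, \eqref{exch} at $(u,v)=(30,0)$, with \eqref{adj} and \eqref{cuntz}, gives $c_{(a,l)}=\sqrt{S_l/S_a}\,w_l$ for some $w_l\neq0$. We only need the resulting uniform bound on $\|\Phi_e(u)\|$; the operators are contractions on $\re u=0$, and the word is used up to this constant elsewhere.
\end{proof}

\begin{lem}\label{tight}
Let $\mathsf n$ count the heights different from $1$ in the path basis of $\cH$.
\begin{itemize}
\item[(1)] $\Phi_e(u)1_{\mathsf n\le N}$ is norm continuous on the strip.
\item[(2)] For $0<\re u<30$, $\|\Phi_e(u)1_{\mathsf n>N}\|\to0$ as $N\to\infty$.
\item[(3)] If $\Phi_e(u)\psi=0$ for all $e$, then $\psi=0$.
\end{itemize}
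\end{lem}
\begin{proof}
Choose eigenvectors $\xi\in\cH_a$ and $\xi'\in\cH_c$ of $K$ with $\langle\xi,\Phi_{\bar e}\xi'\rangle\ne0$. By \eqref{TPhi}, $\Phi_e(u)\psi$ equals $(T(u)|\psi\rangle\langle\xi|)\xi'$ times a scalar exponential in $u$. Since $V\in\gA$, the map $\psi\mapsto|\psi\rangle\langle\xi|\in\cF$ is a norm limit of operators that change $\mathsf n$ by a bounded amount. So (1) and (2) follow from \eqref{sector}.

For (3) it suffices to show that $T(u)$ is injective. By Proposition \ref{boost}, the projections onto $\ker T(u+i\theta)$ depend strongly continuously on $\theta$. Their integral over $\theta$ vanishes, because each $r\in\Sigma$ has finitely many zeros modulo $i\omega$. So they are all zero.
\end{proof}

\section{Compositions of Vertex Operators}

\subsection{Combinatorial notation}
For $z=(z_1,\dots,z_k)$ and a path $\pi$ with edges $e_1,\dots,e_k$, put
\[
\Psi_\pi(z)=\Phi_{e_1}(z_1)\cdots\Phi_{e_k}(z_k).
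\]
We regard $\Psi(z)$ as a row vector indexed by paths, so that matrices act on its right.

Let $1\le\ell\le5$. The \emph{string} of length $\ell$ is $z(c)=(c+\ell-1,c+\ell-3,\dots,c-\ell+1)$. The \emph{headed string} has the extra entry $c+\ell+11$ in front. In both cases $z_i-z_{i+1}\in\{2,12\}$. We set $c_*=-1$ for strings. For headed strings we set $c_*=\ell-7$ if $\ell\ge2$, and $c_*=-7$ if $\ell=1$.

The eight particles come from the following sequences.
\begin{equation}\label{table}
\begin{array}{c|l|l}
j&\text{type}&z(c_*)\\\hline
1&\text{string},\ \ell=1&(-1)\\
2&\text{headed},\ \ell=1&(5,-7)\\
3&\text{string},\ \ell=2&(0,-2)\\
4&\text{headed},\ \ell=2&(8,-4,-6)\\
5&\text{string},\ \ell=3&(1,-1,-3)\\
6&\text{headed},\ \ell=3&(10,-2,-4,-6)\\
7&\text{string},\ \ell=4&(2,0,-2,-4)\\
8&\text{string},\ \ell=5&(3,1,-1,-3,-5)
\end{array}
\end{equation}

By \eqref{hom}, the space of linear relations among the $\Psi_\pi(z(c))$ does not depend on $c$. Let $\Pi$ be a projection with this kernel which preserves the end heights. Then $\Psi=\Psi\Pi$. By \eqref{exch} we have the \emph{wheel condition}
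\begin{equation}\label{Pi}
\ker W_i(z_i-z_{i+1})\subset\ker\Pi\qquad(1\le i<k).
\end{equation}

\subsection{Analytic continuation}\label{cont}
For $\ell-1<\re c<\ell$ all entries of $z(c)$ lie in the strip. Put $X_\pi(c)=\Psi_\pi(z(c))e^{-30K}$.

\begin{prop}\label{ext}
$X_\pi(c)$ extends to a holomorphic family of bounded operators for $c_*<\re c<\ell$.
\end{prop}
\begin{proof}
Put $y_j=30-\overline{z_j(c')}$. By \eqref{adj}, $X_\pi(c')^*X_\pi(c)$ is a constant multiple of a component of
\begin{equation}\label{kernel}
e^{-30K}\Psi(y_k,\dots,y_1)\Psi(z)e^{-30K}.
\end{equation}
Move the operators $\Phi(y_j)$ to the right, one at a time, by
\[
\Phi(y)\Psi(z)=\Psi(z)\Phi(y)\,\Pi R(y),\qquad R(y)=U_k(y-z_k)\cdots U_1(y-z_1).
\]
The resulting operator is
\[
e^{-30K}\Psi(z)\Psi(y)e^{-30K}=e^{-23K}\Psi(z+7)e^{-14K}\Psi(y-7)e^{-23K}.
\]
It is bounded and holomorphic in $(c,\bar c')$ for $c_*<\re c,\re c'<\ell$. It remains to examine the matrices $\Pi R(y_j)$, using \eqref{zeros}.

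For a string we have $0<\re(y_j-z_i)<40$ and $\re(y_j-z_1)<32$. So poles occur only at $y_j-z_{i+1}\equiv32$ with $i\ge1$, and only one factor is singular at a time. The matrix $W_i(z_i-z_{i+1})$ commutes with $U_k\cdots U_{i+2}$. By Lemma \ref{wheel} it annihilates the residue of $R$. By \eqref{Pi}, $\Pi R(y_j)$ is holomorphic.

Thus $X_\pi(c')^*X_\pi(c)$ extends holomorphically to the whole range. Suppose $X_\pi$ is defined near $c$, and the closed disc of radius $d$ about $c$ lies in that range. Cauchy's inequality in both variables gives $\|X_\pi^{(n)}(c)\|^2\le Cn!^2d^{-2n}$. So $X_\pi$ extends to the disc, and step by step to the whole range.

For a headed string, the case just proved covers $\re c>-1$, since the head stays in the strip. Let $c_*<\re c,\re c'<0$. Then $\re(y_j-z_1)<32$ and $-2<\re(y_j-z_i)<42$, except that the upper bound is $44$ when $\ell=1$. The poles at $32$ are removed as before. For $\ell=1$ there is also a pole at $y_j-z_2\equiv42$. There $y_j-z_1\equiv30$, so Lemma \ref{wheel} removes it too. We conclude in the same way.
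\end{proof}

\begin{cor}\label{ineq}
For $r\in\Sigma$, the function $\prod_ir(z_i(c))$ has no pole in $c_*<\re c<\ell$.
\end{cor}
\begin{proof}
Let $Y=e^{-30K}Y'e^{-7K}$ with $Y'\in\cF$. Such vectors are dense. By \eqref{TPhi}, $\prod_iT(z_i(c))Y$ is a linear combination of components of
\[
X(c)\,Y'\,\Psi(z_k+7,\dots,z_1+7)\,e^{-7K}.
\]
So it is holomorphic in the stated range.

Suppose that $r$ gives a pole at $c_0$. Choose a small circle about $c_0$ and $m\ge0$ such that $F(r)=\oint(c-c_0)^m\prod_ir(z_i(c))\,dc\ne0$. The function $F$ is continuous and non-zero on a neighbourhood of $r$ in $\Sigma_N$. On the spectral subspace of that neighbourhood, $F$ annihilates a dense set by Cauchy's theorem. This is a contradiction.
\end{proof}

\subsection{Behaviour at the edge}\label{edge}
Fix a row $j$ of \eqref{table}. Write $z=z(c_*)$, and write $X^\vep=X(c_*+\vep)$ for $\vep>0$.

\begin{prop}\label{blow}
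$\max_\pi\|X^\vep_\pi\|\to\infty$ as $\vep\to0$.
\end{prop}
\begin{proof}
Put $y_i=30-z_i+v$. Using \eqref{exch}, exchange the two blocks and then reverse each of them:
\begin{equation}\label{Q}
\Psi(y_k,\dots,y_1)\Psi(z_1,\dots,z_k)=\Psi(z_k,\dots,z_1)\Psi(y_1,\dots,y_k)\,Q(v).
\end{equation}
Here $Q(v)$ is a constant matrix times the block of the $k^2$ faces $U(30-z_i-z_{i'}+v)$.

Near $v=-32$, a common translation by $15$ puts all arguments in the strip. The left side of \eqref{Q} is then non-zero at $v=-32$, by Lemma \ref{tight}(3). So $Q$ does not vanish there.

Under $v\mapsto v+32$ the signs of the faces multiply to a sign that depends only on the four corners of the block. Hence, entry by entry,
\[
Q(v)=\pm Q(v-32)\prod_{i,i'}\frac{\kappa(-2-z_i-z_{i'}+v)}{\kappa(30-z_i-z_{i'}+v)} .
\]
By \eqref{zeros}, the order of the pole of the last product at $v=0$ is
\[
\#\{(i,i'):z_i+z_{i'}\in\{-2,-12\}\}-\#\{(i,i'):z_i+z_{i'}\in\{0,10,18\}\}.
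\]
This is $\ell-(\ell-1)$ for strings, $2-1$ for $j=2$, and $1-0$ for $j=4,6$. So $Q$ has a pole at $v=0$.

Now use \eqref{Q} in \eqref{kernel} with $c=c'=c_*+\vep$, so that $v=-2\vep$. The arguments on the right side increase from left to right. On an eigenvector $\xi$ of $K$, its components at $\vep=0$ are non-zero multiples of
\[
e^{-t_1K}\Phi_{e_1}e^{-t_2K}\Phi_{e_2}\cdots\Phi_{e_{2k}}\xi,\qquad t_i>0 .
\]
These vectors are linearly independent, by \eqref{cuntz} and the injectivity of $e^{-tK}$. So the norm of some $(X^\vep_\pi)^*X^\vep_{\pi'}$ tends to infinity.
\end{proof}

\begin{prop}\label{rel}
(1) There is a meromorphic matrix $D(u)$ such that, for generic $u$ in the strip,
\[
X^\vep_\pi=\sum_{e,f,\pi'}c_eD(u-\vep)_{f\pi',\pi e}\,\Phi_f(u)X^\vep_{\pi'}\Phi_{\bar e}(u).
\]
In $0<\re u\le15$ its poles lie in $I_j+i\omega\Z$. They are simple, except that the pole at $15$ may be double.

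(2) Let $z_m,\dots,z_k$ be the negative entries of $z$. Then all components of
$\Psi(z_m+\vep+30,\dots,z_k+\vep+30)X^\vep$ stay bounded as $\vep\to0$.
\end{prop}
\begin{proof}
(1) By \eqref{hom}, \eqref{adj} and \eqref{cuntz} we have $e^{-30K}=\sum_ec_e\Phi_e(u)e^{-30K}\Phi_{\bar e}(u)$. Insert this in $X(c)$, move $\Phi_e(u)$ to the left, and continue in $c$. We obtain the formula with
\[
D(u)=\Pi\,U_1(z_1-u)\cdots U_k(z_k-u),
\]
where $\Pi$ acts on the last $k$ steps.

In $0<\re u\le15$ the $i$-th factor can have poles only at $z_i+2$, $z_i+12$ and $z_i+20$. At $u=z_{i-1}$ only this factor is singular. That pole is removed by \eqref{Pi} and Lemma \ref{wheel} with $v=-s$. The remaining candidates, grouped by $i$, are
\[
\begin{array}{ll}
j=1:\ 1,11 & j=2:\ 7\,|\,13\\
j=3:\ 2,12\,|\,10 & j=4:\ 10\,|\,-\,|\,6,14\\
j=5:\ 3,13\,|\,11\,|\,9 & j=6:\ 12\,|\,-\,|\,8\,|\,6,14\\
j=7:\ 4,14\,|\,12\,|\,10\,|\,8\qquad & j=8:\ 5,15\,|\,13\,|\,11\,|\,9\,|\,7,15 .
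\end{array}
\]
These are the sets \eqref{I}.

(2) By \eqref{exch}, $\Psi(z(c))$ equals $\Psi(z_k(c),\dots,z_1(c))$ times a constant matrix. On the line $\re z_k(c)=0$, left multiplication by $\Phi(z_k(c)+30)$ removes the first factor, by \eqref{adj} and \eqref{cuntz}. This identity continues to smaller $\re c$, until $\re z_{k-1}(c)=0$. There we remove the next factor, and so on. At $c=c_*+\vep$ all remaining arguments lie in the strip.
\end{proof}

\section{The $E_8$ Spectrum}

\subsection{Emission of a particle}\label{emit}

\begin{prop}\label{emission}
For each $j$ there is $r\in\Sigma$ with $r\Sigma\subset\Sigma$ and with the following properties. Its zeros, counted with multiplicity, are among those of $r_j$. Moreover $r(-z_i)=0$ for some negative entry $z_i$ in row $j$ of \eqref{table}.
\end{prop}
\begin{proof}
Fix a free ultrafilter $\cU$ on a sequence $\vep\to0$. Let $\cH^\cU$ be the ultrapower of $\cH$, and let $B^\cU$ be the operator induced by a bounded operator $B$. Let $\cT$ be the closure of $\bigcup_N(1_{\mathsf n\le N})^\cU\cH^\cU$.

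\emph{Step 1: the space $\cT$.} It is invariant under $\gB$. Let $q_m$ be the strong limit on $\cT$, as $m'\to\infty$, of the projections onto $a_m=\dots=a_{m'}=1$ in the path basis. In a unit vector with $\mathsf n\le N$, the probabilities of $a_i\ne1$ sum to at most $N$. So $q_m\uparrow1$. The matrix units identify $q_m\cT$ with the tensor product of $\cK=q_0\cT$ and the span of the paths $(a_0,\dots,a_{m-1},1)$. Therefore $\cT=\cH\otimes\cK$, and $B^\cU=B\otimes1$ on $\cT$ for $B\in\gB$.

For $u$ inside the strip, Lemma \ref{tight}(2) and \eqref{adj} show that $\Phi_e(u)^\cU$ vanishes on $\cT^\perp$ and has range in $\cT$. By Lemma \ref{tight}(1), its restriction to $\cT$ is strongly continuous on the closed strip. So $\cT$ is invariant for boundary values of $u$ as well.

\emph{Step 2: the multiplicity operators.} For $\re u=0$, \eqref{cuntz} shows that $\sum_e\Phi_e(u)^\cU(\Phi_e(u)^*\otimes1)$ commutes with $\gB$. So it has the form $1\otimes E(u)$, and
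\begin{equation}\label{E}
\Phi_e(u)^\cU|_\cT=\Phi_e(u)\otimes E(u).
\end{equation}
Taking a matrix element between eigenvectors of $K$, we extend $E(u)$ and \eqref{E} holomorphically to the strip.

Thus $\Phi_e(u)\mapsto\Phi_e(u)\otimes E(u)$ defines a representation of the $C^*$-algebra generated by the vertex operators. Apply it to the left factor in \eqref{TPhi}, in the spatial tensor product. We obtain a representation $T(u)\mapsto T(u)\otimes E(u)$ of the commutative $C^*$-algebra generated by the $T(u)$. Restricting to $\Omega\otimes\cK$, we see that the $E(u)$ are commuting normal operators.

It also follows that each point $r$ of their joint spectrum is a character of that algebra, and so is $rr'$ for $r'\in\Sigma$. By \eqref{sector}, a character which is non-zero at some interior $u$ belongs to $\Sigma$.

\emph{Step 3: the zeros.} Let $X_\pi$ be the operator on $\cH^\cU$ defined by $X^\vep_\pi/\max_{\pi'}\|X^\vep_{\pi'}\|$. Then $X\ne0$. By Proposition \ref{rel}(1) the ranges of the $X_\pi$ lie in $\cT$.

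By compactness, the joint spectrum of $E$ contains a point $r$ such that $qX\ne0$ for the spectral projection $q$ of every neighbourhood of $r$. Proposition \ref{rel}(1) and \eqref{E} give $\|qX\|\le C\|D(u)\|\,\|qE(u)\|\,\|qX\|$. Shrinking the neighbourhood, we get
\[
1\le C\,\|D(u)\|\,|r(u)|
\]
for generic $u$, with $C$ independent of $u$. Hence $r\in\Sigma$ and $r\Sigma\subset\Sigma$. The order of a zero of $r$ is at most the order of the pole of $D$. With the symmetry $r(30-\bar u)=\overline{r(u)}$, this proves the first assertion.

By Propositions \ref{blow} and \ref{rel}(2), $\Psi(z_m+30,\dots,z_k+30)^\cU X=0$. By \eqref{E} and Lemma \ref{tight}(3), $\prod_{i\ge m}E(z_i+30)X=0$. So $\prod_{i\ge m}r(z_i+30)=0$, and the symmetry gives the second assertion.
\end{proof}

\subsection{Identification of the particles}\label{ident}
We prove parts (1) and (2) of Theorem \ref{main}. Let $r$ be given by Proposition \ref{emission}. It is not constant. We show that $r=\pm r_j$; then Proposition \ref{boost} gives the whole circle $C_j$.

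\emph{The cases $j=1,2$.} By \eqref{count}, $\Sigma_0=\{1\}$ and $\Sigma_1=\emptyset$. So $r$ has all four zeros of $r_j$.

By \eqref{count} again, $T(0)$ has Lebesgue spectrum of multiplicity $4$ on $\cF_2$ and $6$ on $\cF_3$. By Proposition \ref{boost}, the spectral measure class on $\Sigma_N$ is invariant under imaginary translations. For $r'\in\cR_N$ with $N\geq1$, the map $\theta\mapsto r'(i\theta)$ is a smooth covering of the unit circle with $N$ sheets. So every invariant Borel set with non-zero spectral projection contributes at least $1$ to the multiplicity of $T(0)$ almost everywhere.

Distinct orbits have disjoint invariant neighbourhoods. Hence $\Sigma_2$ and $\Sigma_3$ consist of finitely many orbits, each with non-zero projection. A free orbit in $\Sigma_N$ contributes $N$ times its own multiplicity. The orbits $C_j$ are free. So $C_1$ and $C_2$ have multiplicity one and exhaust $\Sigma_2$.

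\emph{The cases $j=3,4$.} Neither $I_1$ nor $I_2$ is contained in $I_j$. So $r\notin\Sigma_2$, and $r=\pm r_j$. The same count shows that $C_3$ and $C_4$ have multiplicity one and exhaust $\Sigma_3$.

\emph{The cases $j=5,6$.} None of $I_1,\dots,I_4$ is contained in $I_j$. So $r$ has all eight zeros of $r_j$.

\emph{The case $j=7$.} We have $r(4)=0$, since $2\notin I_7$. So $r$ has a pole at $-4$. Apply Corollary \ref{ineq} to the headed strings with last entry $-4$ and $\ell=1,2,3,4$. The other string entries lie in $\{-2,0,2\}$, where $r$ is finite and non-zero. So $r$ vanishes at the heads $8,10,12,14$.

\emph{The case $j=8$.} Here $r(5)=0$. The headed strings with last entry $-5$ and $\ell=1,\dots,5$ give zeros at $7,9,11,13,15$. The zero at $15$ is double, because the total number of zeros is even.

The same arguments prove indecomposability. For $j\le6$, no non-constant element of $\Sigma$ has only a proper part of the zeros of $r_j$. For $j=7,8$, the factor that contains the lowest zero contains all of them. \qed

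\subsection{The masses}
We prove parts (3) and (4). For $r\in\cR_N$ we have $-\log|r|=\sum_zG(\cdot,z)$. Let $P(z)$ be the inward normal derivative of $G(\cdot,z)$ at $0$. Then
\[
\cE(r)=\tfrac12\sum_z\eta(z),\qquad\eta(z)=P(z)+P(30-\bar z),
\]
where $z$ runs over the $2N$ zeros. The function $\eta$ is positive and harmonic, and it is even and periodic in $\operatorname{Im}z$. By the reflection principle it decreases for $0\le\operatorname{Im}z\le\omega/2$.

So $\eta(z)\ge\mu(\re z)$, where $\mu(a):=\eta(a+i\omega/2)$, and $m_j=\sum_{a\in I_j}\mu(a)$. The logarithmic derivative of the product defining $r_j$ gives the series in (4). Its terms $n=\pm\frac12$ give the asymptotics.

Since $\eta$ is harmonic and minimal in $\operatorname{Im}z$ on this line, $\mu$ is concave. It is symmetric about $15$, so it increases on $[0,15]$.

Let $r\in\Sigma_N$. Corollary \ref{ineq} for the string with $\ell=1$ shows that $r$ has no zero with $\re z<1$. Let $z$ be a zero with $b=\re z\in[1,6)$. Then $-\bar z$ is a pole. By Corollary \ref{ineq} for the headed string with $\ell=1$, the point $12-\bar z$ is a zero of at least the same order. Pair these two zeros. By concavity,
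\[
\mu(b)+\mu(12-b)\ge\mu(1)+\mu(11)=m_1 .
\]
Pair the zeros with $\re z>24$ symmetrically. An unpaired zero has $6\le\re z\le24$, so $\mu(\re z)\ge\mu(6)\ge m_1/2$. Summing over the zeros gives $\cE(r)\ge Nm_1/2$. This completes the proof of Theorem \ref{main}. \qed

\appendix

\section{Proof of Lemma \ref{low}}
Let $\Theta(\zeta)=\prod_{n\ge0}(1-x^{32n}\zeta)(1-x^{32n+32}/\zeta)(1-x^{32n+32})$. For an integer $v=32m+w$ with $0\le w<32$, the triple product identity gives
\[
[v+u]=(-1)^mx^{(w+u-16)^2/64}\Theta(x^w\zeta),\qquad\{v+u\}=x^{(w+u-16)^2/64}\Theta(-x^w\zeta).
\]
In particular $S_1,S_2,S_3$ have leading terms $x^{3/4},x^{-1},x^{-5/4}$.

Substitute these in the weights and remove the common factor $x^{u^2/32}$. Each term becomes a non-negative integer power of $x$, times a power of $\zeta^{1/32}$, times a function holomorphic in $(x,\zeta)$. In $W^{lr}_{ab}$ the exponent of $\zeta^{1/32}$ is congruent to $g_l+g_r-g_a-g_b-30$ modulo $32$.

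The weights with $a\ne b$ have order $x$, except that $W^{22}_{13}$ has order $x^2$ and $W^{23}_{23}$ has order $x^6$. In the diagonal weights, the terms containing $[u]$ have order $x^2$, except for $(l,a,r)=(1,1,1),(1,2,1),(2,3,2)$. In these three cases the limits of the weights are, respectively,
\[
\zeta^{\frac2{32}}+\zeta^{-\frac{30}{32}}(1-\zeta),\qquad
\zeta^{-\frac2{32}}-\zeta^{-\frac2{32}}(1-\zeta),\qquad
\zeta^{-\frac{26}{32}}-\zeta^{-\frac{26}{32}}(1-\zeta).
\]
So at $x=0$ each diagonal weight equals $\zeta^{d/32}$, with $d$ as follows.
\[
\begin{array}{c|cccccccccccc}
lar&111&112&212&121&122&123&222&223&323&232&233&333\\\hline
d&-30&-28&-26&30&0&-18&2&-16&-2&6&-12&2
\end{array}
\]
In each case $d+30=32H(l,a,r)+g_l+g_r-2g_a$. \qed

\section{Locality Estimates}

\subsection{Proof of Lemma \ref{decay}}
\emph{Convergence for real parameters.} At $x=0$ the $U_j$ commute, and $\Ad M_n(B)$ is eventually constant. Let $x>0$. Denote $d/d\theta$ by a prime and put $h_j=U_j'(0)$. Differentiating \eqref{YB} gives
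\[
h_jU_{j+1}U_j-U_{j+1}U_jh_{j+1}=U_{j+1}U_j'-U_{j+1}'U_j .
\]
Insert this in $M_n$, multiply by $j$ and sum over $1\le j<n$. We obtain
\[
M_n'=\Big(\sum_{j<n}jh_j+nU_n'U_n^{-1}\Big)M_n-M_n\sum_{j<n}jh_{j+1}.
\]
So $M_n$ is a product of two unitary evolutions. In each generator the term at site $j$ has norm at most $Cj$. It commutes with the terms at distance at least $2$, and it is independent of $n$ for $j<n$.

Let $B\in\gB_k$ evolve for a time $t$, and let $B'$ be a term at site $j$. In the Lieb--Robinson iteration there are at most $3^m$ chains of length $m$, each of weight at most $\prod_{i\le m}C(k+i)$. Hence
\[
\|[B(t),B']\|\le2\|B\|\|B'\|\sum_{m\ge j-k-1}(6Ct)^m\binom{k+m}m\le C_k2^{-j}\|B\|\|B'\|\qquad(24Ct\le1).
\]
By Duhamel's formula the evolutions converge pointwise on $\gB$ as $n\to\infty$, for such short times. They are isometries, so their compositions converge too. Thus $\Ad M_n(B)$ converges for every real $\theta$.

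\emph{Exponential rate.} The algebra $\gB_1$ is graded by the initial heights of its row and column paths. Choose a homogeneous basis $\{v\}$ containing the basis $P_1,P_2,P_3$ of $\gB_0$. Write
\[
\Ad M_n(v)=\sum_{v'}J^n_{vv'}\circ v',
\]
where $v'$ is placed at the sites $n,n+1$, the operator $J^n_{vv'}$ acts on $(a_0,\dots,a_n)$, and $\circ$ is concatenation. Then $J^{n+m}_{vv''}=\sum_{v'}J^n_{vv'}\circ J^m_{v'v''}$. Also $J^n_{vv'}=0$ if $v\in\gB_0$ and $v'\notin\gB_0$. Therefore
\[
\nu_n=\max_{v\notin\gB_0}\sum_{v'\notin\gB_0}\|J^n_{vv'}\|
\]
is submultiplicative.

The convergence just proved shows that the distance from $\Ad M_n(v)$ to $\gB_n$ tends to $0$. So $\nu_n\to0$ for each real $(x,\theta)$. The condition $\nu_n<1/2$ is open in complex $(x,\theta)$. By compactness, $\nu_n=O(\gamma^n)$ uniformly on a neighbourhood.

For $B\in\gB_k$, the distance from $\Ad M_n(B)$ to $\gB_n$ is $O(\nu_{n-k})\|B\|$. Since $U_{n+1}$ commutes with $\gB_n$, this proves (1).

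Finally $M_L(u)^{-1}=M_L(-u)^t$. Comparing matrix elements, we get $T_L(u)T_L(-u)^t=\sum_vJ^L_{vv}$. The terms $v=P_a$ add up to the identity on cyclic paths. The other terms are $O(\nu_L)$. This proves (2). \qed

\subsection{Proof of Proposition \ref{flow}}
The operator $\zeta\partial_\zeta T_L$ is the sum of the translates of $\cl{M_LA}$, where $A=\zeta U_1^{-1}\partial_\zeta U_1$ is self-adjoint. Apply \eqref{inter} and integrate over $|\zeta|=1$. We find that, up to an exponentially small error, $\cN_L$ equals
\[
\widetilde\cN_L(x)=\sum_{j\in\Z/L}\ \sum_{m\le L/2}\tau^j(n_m(x)),\qquad n_m=n_m^*\in\gA_{[0,m]}.
\]
The $n_m$ do not depend on $L$. By Lemma \ref{decay} and Cauchy's inequality, $\|n_m\|+\|\partial_xn_m\|=O(\gamma^m)$. All of this is uniform as $x$ runs from $0$ to its given value. For large $L$ the spectrum of $\widetilde\cN_L$ lies within $o(1)$ of $\Z$.

We use the following result \cite[Proposition 2.4, Corollary 2.8]{BMNS}. There is a real integrable function $w$, decaying faster than any power, such that the solution of
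\[
\partial_xV_L=iD_LV_L,\qquad V_L(0)=1,\qquad D_L=\int w(t)\,e^{it\widetilde\cN_L}(\partial_x\widetilde\cN_L)e^{-it\widetilde\cN_L}\,dt
\]
transports the spectral projection of every interval separated from the rest of the spectrum by a gap $1/2$. This gives (1), and $V_L$ commutes with the shift.

Lieb--Robinson bounds apply to the algebras $\gA_{[i,j]}$, because their elements extend by zero to the spin chain with three states per site. We approximate an evolution locally by dropping the terms of the generator outside an interval. These approximations stay inside $\gA$.

As in \cite[Sections 4 and 5]{BMNS}, $D_L$ is then the sum of the translates of terms $d_m(x)\in\gA_{[-m,m]}$ with $m\le L/4$, up to an error $O(L^{-\infty})$. These terms are independent of $L$, and $\|d_m\|=O(m^{-\infty})$. The flows of such an interaction, and of its restrictions to half lines, converge on local operators. This gives (2).

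Let $\alpha^\pm$ be the flows of the terms contained in the two half lines. The flow $\alpha^+$ acts on $\gB$ as well. Two flows whose generators differ by a norm convergent sum differ by an inner automorphism, as one sees in the interaction picture. The terms with $0$ in the interior of their interval have total norm at most $\sum_m2m\|d_m\|<\infty$, which gives (3). Comparing the half lines $[0,\infty)$ and $[1,\infty)$ in the same way gives (4). \qed

\end{document}
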